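# Logarithmic stability in Gel'fand's inverse interior spectral problem under Ricci curvature bounds, and its optimality

Claude

*Autonomous unpublished manuscript*

**Abstract.** Suppose that the eigenvalues of the Laplacian on a closed Riemannian manifold, and its eigenfunctions on a small ball, are known with error $\delta$. We show that they determine the manifold up to $C(\ln\frac1\delta)^{-c}$ in the Gromov–Hausdorff distance. Besides a diameter bound and a lower Ricci bound, we need only one of two assumptions: an upper Ricci bound with a lower volume bound, or a lower bound for the injectivity radius. We also construct metrics on a torus, bounded in $C^m$, for which no rate better than a power of the logarithm holds. The proof rests on a Carleman estimate for holomorphic families, which continues waves up to the light cone along most geodesics.

## 1. Introduction

### 1.1. Interior spectral data and classes of manifolds

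Throughout, $(M,g,p)$ is a smooth closed connected Riemannian manifold of dimension $n\ge2$ with a base point. The eigenvalues of $-\Delta$ are $0=\lambda_0<\lambda_1\le\dots$, with real orthonormal eigenfunctions $\varphi_j$. Fix $r_0\in(0,1]$. The *interior spectral data* (ISD) consist of the ball $B=B(p,r_0)$ with its metric and of the pairs $(\lambda_j,\varphi_j|_B)$.

**Definition 1.** Given $R,D,v,i_0>0$, let $\mathbf M$ be the class of $(M,g,p)$ with $\mathrm{Ric}\ge -R$ and $\operatorname{diam}M\le D$ that satisfy at least one of the following conditions:

- **(A)** $\mathrm{Ric}\le R$ and $\operatorname{vol}M\ge v$;
- **(B)** $\operatorname{inj}M\ge i_0$.

**Definition 2.** The ISD of $M_1$ and $M_2$ are *$\delta$-close* if the following hold.

1. There is a diffeomorphism $\Psi:B_1\to B_2$ with $\Psi(p_1)=p_2$ and $(1+\delta)^{-1}g_1\le\Psi^*g_2\le(1+\delta)g_1$.
2. The eigenvalues below $1/\delta$ of both manifolds are covered by disjoint open intervals $I\subset(-\delta,\delta^{-1}+\delta)$ of length less than $\delta$. Each interval contains equally many eigenvalues of $M_1$ and $M_2$, and the one containing $0$ contains no other.
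3. For each $I$, the corresponding spectral subspace of $M_1$ has an orthonormal basis $\{\psi_j:\lambda^2_j\in I\}$ with $\sum_{\lambda_j^2\in I}\|\psi_j-\varphi^2_j\circ\Psi\|^2_{L^2(B_1)}\le\delta^2$.

Upper indices on $\lambda_j$ and $\varphi_j$ label the manifold. This is Definition 3 of Bosi, Kurylev and Lassas [BKL], except that their $\Psi$ is an orthogonal map in normal coordinates. Such coordinates need not exist in case (A).

### 1.2. The main results

We write $d_{GH}$ for the pointed Gromov–Hausdorff distance.

**Theorem 1.** *There are $C,c>0$, depending only on $n,R,D,v,i_0,r_0$, such that if $M_1,M_2\in\mathbf M$ have $\delta$-close ISD and $0<\delta\le1/2$, then*
$$d_{GH}\big((M_1,p_1),(M_2,p_2)\big)\le C\Big(\ln\frac1\delta\Big)^{-c}.$$

The main theorem of [BKL] gives $C(\ln\ln\frac1\delta)^{-c}$. It assumes both (A) and (B), as well as bounds for three derivatives of the Ricci tensor. The remaining logarithm cannot be removed, even in that smaller class.

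**Theorem 2.** *Let $n\ge2$ and $m\ge7$. There are a smooth metric $g_*$ on the $n$-torus, a ball $B$ and $C,c>0$ with the following property. For every small $\delta$ there are smooth metrics $g_1,g_2$, equal to $g_*$ near $B$, with $\frac12g_*\le g_i\le2g_*$ and $\|g_i\|_{C^m}\le C$, whose ISD are $\delta$-close with $\Psi=\mathrm{id}$, and*
$$d_{GH}(g_1,g_2)\ge c\Big(\ln\frac1\delta\Big)^{-8m}.$$
*This holds also for the unpointed distance.*

The modulus of continuity is thus determined up to the exponent. We do not find the best exponent, and we do not treat a lower Ricci bound without (A) or (B).

**A note on constants.** The letters $c,C$ denote positive constants that may change between lines. In Sections 2–4 they are *uniform*: they depend only on $n,R,D,v,i_0,r_0$ and on parameters fixed at the start of the statement in question. "Small" is meant in the same sense.

### 1.3. Earlier results and outline

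Uniqueness in Gel'fand's problem goes back to the Boundary Control method [BK] and Tataru's theorem [Ta]. Stability without a rate was proved in [AKKLT]. Double-logarithmic estimates appear in [BKL], for manifolds with boundary in [BILL], and for Schrödinger operators in [Lu]. They use quantitative unique continuation [BKL2, LL], with a constant that grows exponentially as one approaches the light cone; see also [FO].

Lu [Lu] asked for a quantitative estimate when only the Ricci curvature, the diameter and the injectivity radius are bounded. Honda and Lu [HL] proved stability without a rate, for heat kernel data, in case (A). They also posed the problem for a lower Ricci bound. Theorem 1 answers Lu's question for zero potential and the Gromov–Hausdorff distance, and in case (B) it needs no upper curvature bound.

Exponential instability is known for data at a fixed frequency or on a finite time interval [Ma, KRS, BLOS]. Those examples do not give Theorem 2. Definition 2 requires about $\delta^{-n/2}$ eigenvalues to match, including those of modes trapped far from $B$.

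Section 2 shows that most geodesics are covered by few balls carrying good distance functions. Section 3 proves the unique continuation estimate. Gaussian smoothing in time and harmonic extension come from [Ro, Ta]; the main new step is Lemma 6. Section 4 proves Theorem 1 by localizing an operator that intertwines the two Laplacians, in the spirit of transplantation [Be]. Section 5 proves Theorem 2 and is independent of the rest.

## 2. Geometric preliminaries

### 2.1. Properties of the class $\mathbf M$

In case (B) the volume is bounded below by Berger's inequality. Hence, in both cases, $\operatorname{vol}B(x,\rho)$ is comparable to $\rho^n$ for $\rho\le D+1$. The heat kernel satisfies [CY, LY]
$$c\,e^{-d(x,y)^2/4t}\le p_t(x,y)\le Ct^{-n/2}e^{-d(x,y)^2/5t},\qquad0<t\le1. \tag{2.1}$$
We also use the standard bound
$$j+\|\varphi_j\|_{C^1}\le C(1+\lambda_j)^C. \tag{2.2}$$

Let $r_h(x)$ be the largest $\rho$ for which there are harmonic coordinates centred at $x$, ranging over a Euclidean ball of radius $\rho$, with $|g-I|+\rho|\partial g|\le10^{-3}$. Put
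$$\varrho=\min(r_h,1)\ \text{ in case (A)},\qquad\varrho\equiv1\ \text{ in case (B)}.$$
This function is $2$-Lipschitz.

Cheeger and Naber [CN, Theorem 1.8 and Remark 1.11] proved that if $|\mathrm{Ric}|\le n-1$ and $\operatorname{vol}B(x,1)\ge v$, then $\{r_h\le t\}\cap B(x,1)$ has volume at most $C(n,v)t^2$. After rescaling we obtain, in both cases,
$$\int_{B(x,\rho)}\varrho^{-1}\le C\rho^{n-1},\qquad\rho\le D+1. \tag{2.3}$$

Write $d_x=d(x,\cdot)$, and let $[x,z]$ be a shortest geodesic. The next lemma is a form of the segment inequality [CC].

**Lemma 1.** *For $x\in M$, $\rho\le D+1$ and $0<\gamma<1/2$,*
$$\int_{B(x,\rho)}\Big(\int_{[x,z]\setminus B(x,\gamma)}\varrho^{-1}\Big)dz\le C\rho^n\ln\frac1\gamma .$$

**Proof.** Before the cut locus, the volume density in polar coordinates satisfies $\mathcal J(t')\le C(t'/t)^{n-1}\mathcal J(t)$ for $t\le t'$. By Fubini's theorem, the left side is at most $C\rho^n\int_{M\setminus B(x,\gamma)}\varrho^{-1}d_x^{1-n}$. By (2.3), each dyadic annulus contributes at most $C$ to this integral. ∎

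### 2.2. Approximate distance functions

The following estimates are due to Brocks; see [DW]. We include the proof.

**Lemma 2.** *In case (B), for small $\rho$, the map $\exp_x$ changes lengths in the ball of radius $\rho$ by a factor $1+O(\sqrt\rho)$. Moreover $|\Delta d_x-(n-1)/d_x|\le C$ on $B(x,\rho)\setminus\{x\}$.*

**Proof.** Let $\xi$ be a unit speed geodesic with $\xi(0)=x$. For $0\le t\le i_0/3$, let $S(t)$ be the Hessian of $d_{\xi(-i_0/3)}$ on $\dot\xi(t)^\perp$, in a parallel frame. The sum $d_{\xi(-i_0/3)}+d_{\xi(2i_0/3)}$ is minimal along $\xi$, so Laplacian comparison gives $|\operatorname{tr}S|\le C$. The Riccati inequality $(\operatorname{tr}S)'+|S|^2\le R$ then gives $\int|S|^2\le C$.

Let $E'=SE$ with $E(0)=I$, and put $W=(E^TE)^{-1}$ and $\overline W=t^{-1}\int_0^tW$. Then $E,W,\overline W=I+O(\sqrt t)$ and $\det W=1+O(t)$. Hence $\operatorname{tr}(W-I)$ and $\operatorname{tr}(\overline W-I)$ are $O(t)$.

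The Jacobi matrix with initial data $(0,I)$ is $tE\overline W$, which proves the first claim. The logarithmic derivative of its determinant is
$$\Delta d_x=\operatorname{tr}S+t^{-1}\operatorname{tr}(\overline W^{-1}W)=(n-1)/t+O(1).\qquad∎$$

**Definition 3.** A point $x$ is *$\sigma$-regular at scale $s$* if the following conditions hold for $(M,s^{-2}g)$ at $x$, and also for the product of this manifold with $\mathbb R$ at $(x,0)$ (with $n+1$ in place of $n$).

- **(R1)** There is a chart of Euclidean radius $20$, centred at $x$, with $\|g-I\|_{C^{1/2}}\le1/10$.
- **(R2)** There is a continuous function $r$ on $B(x,13)$ with $|r-d_x|\le\sigma$. It is smooth on $\Omega=\{1/2<r<12\}$, where
$$\big||\nabla r|^2-1\big|\le\sigma,\qquad\big|\nabla|\nabla r|^2\big|+|\Delta r|\le C_0,\qquad|\nabla^2r|\le C_0+Y$$
for some $Y\ge0$ with $\|Y\|_{L^n}\le\sigma^{21}$.

**Lemma 3.** *There are uniform $C_0,c_*$ such that, for small $\sigma$, every $x$ is $\sigma$-regular at all scales*
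$$s\le c_*\min\big(\varrho(x),|\ln\sigma|^{-1}\big).$$
*In case (A), the chart in (R1) can be chosen so that also*
$$|\partial g|\le C,\qquad|\partial g(y)-\partial g(y')|\le C(|y-y'|+\sigma). \tag{2.4}$$

**Proof.** The argument is local and applies equally to $M\times\mathbb R$.

We use the following interior estimate. Let $a^{ij}$ be uniformly elliptic and bounded in $C^{1/2}$. Suppose $|\phi|\le C$ and $a^{ij}\partial_{ij}\phi=F_1+F_2$, with $\|F_1\|_{C^{1/2}}\le C$ and $|F_2|\le\eta\le C$. Then
$$\|\partial^2\phi\|_{L^\ell}\le C(1+\eta\ell),\qquad2\le\ell<\infty. \tag{2.5}$$
Indeed, $\phi$ is bounded in $W^{2,3n}$. Cut it off and represent $\partial^2\phi(y)$ by the fundamental solution with coefficients frozen at $y$, as in [CFL]. The freezing error has kernel $O(|y-y'|^{1/2-n})$ acting on $\partial^2\phi$, so it is bounded. So are the contributions of $F_1$ and of the cut-off. What remains is a Calderón–Zygmund operator applied to $F_2$, and its norm on $L^\ell$ is $O(\ell)$.

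*Case (A).* Rescale so that $\rho=\min(\varrho(x),|\ln\sigma|^{-1})$ becomes $1$. In harmonic coordinates, $g^{ab}\partial_{ab}g_{ij}+2\mathrm{Ric}_{ij}$ is quadratic in $\partial g$, and $|\mathrm{Ric}|\le C\rho^2$. Thus $g$ is locally bounded in $C^{1,1/2}$, and (2.5) gives $\|\partial^2g\|_{L^\ell}\le C$ for $\ell=|\ln\sigma|$.

The mollification $\tilde g$ of $g$ at scale $\sigma^3$ therefore satisfies
$$\|\tilde g\|_{C^2}\le C\sigma^{-3n/\ell}\le C,\qquad\|g-\tilde g\|_{C^1}\le C\sigma^{3/2}.$$
At scale $s\le c_*\rho$, after a linear change of coordinates, $\tilde g$ is as close to $I$ in $C^2$ as we wish. Its distance function $r$ from $x$ is then smooth, with bounded second derivatives, on $\Omega$. This gives (R1), (2.4), and (R2) with $Y=0$.

*Case (B).* By [AC], for each $\varepsilon>0$ there is a uniform radius on which harmonic coordinates exist with scale-invariant norm $\|g-I\|_{C^{1/2}}\le\varepsilon$. At scale $s$ we thus have an arbitrarily large, nearly Euclidean chart in which $\Delta=g^{ij}\partial_{ij}$.

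By Lemma 2, distance functions in this chart satisfy $\Delta d_y=(n-1)/d_y+O(s)$. By (2.5) with $\ell=30n|\ln\sigma|$, they obey $\|\partial^2d_y\|_{L^\ell}\le C$ away from $y$. By interpolation they are $C^1$-close to Euclidean distance functions there.

Choose $n(n+1)/2$ points $y$ at a large fixed distance from $x$, in the directions $e_i$ and $e_i+e_j$. Differentiating $g^{ij}\partial_id_y\partial_jd_y=1$ gives an invertible linear system for $\partial g$. Hence $|\partial g|\le C\sum_y|\partial^2d_y|$ on $B(x,13)$.

So $r=d_x$ satisfies $\|\nabla^2r\|_{L^\ell(\Omega)}\le C'$. The restriction $Y$ of $|\nabla^2r|$ to the set where it exceeds $eC'$ has $\|Y\|_{L^n}\le eC'e^{-\ell/n}\le\sigma^{21}$. ∎

### 2.3. Chains of balls

**Lemma 4.** *Fix $c_0\in(0,1/4]$, $C_2>1$ and $\Lambda\ge1$. There is $a>0$ such that the following holds for small $\sigma$ and $\gamma=\sigma^a$. Let $l\le D+1$, and let $\psi:[0,l]\to(0,1]$ be $2$-Lipschitz with*
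$$\int_0^l\frac{dt}{\psi}\le\Lambda\ln\frac1\gamma,\qquad\max\psi\ge\gamma^\Lambda.$$
*Put $t_0=0$ and*
$$\sigma_j=C_2^j\sigma,\qquad s_j=c_0\min\big(\psi(t_j),|\ln\sigma_j|^{-1}\big),\qquad t_{j+1}=t_j+s_j,$$
*stopping at the first $m$ with $t_m+s_m\ge l$. Then $\sigma_m\le\gamma^{20\Lambda}$, $s_j\ge\gamma^{4\Lambda}$, and $\frac12\le s_{j+1}/s_j\le\frac32$.*

**Proof.** Put $L_j=\ln(1/\sigma_j)=L_0-j\ln C_2$. A full step with $s_j=c_0\psi(t_j)$ contributes at least $2c_0/3$ to the integral. So there are at most $CaL_0$ such steps.

Suppose the recursion has not stopped by the last index with $L_j\ge20\Lambda aL_0$. Since $1/L_j$ increases with $j$, the other steps have total length at least
$$c_0\sum_{L_j\ge C'aL_0}L_j^{-1}\ge c\ln\frac1{C'a},$$
with $c,C'$ independent of $a$. For small $a$ this exceeds $D+1$, a contradiction.

Since $|(\ln\psi)'|\le2/\psi$, we have $\psi\ge\gamma^{3\Lambda}$. The remaining claims follow. ∎

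### 2.4. Distances to most points of a ball

For bounded sectional curvature, results of the next kind appear in [BKL, FILLN].

**Proposition 1.** *Fix $r_1\in(0,1]$. There are $\theta,c,C>0$ such that if $|d(y,z)-d(y',z)|\le\varepsilon$ for all $z\in B(p,r_1)$ outside a set $Z$ of volume at most $\theta$, then $d(y,y')\le C\varepsilon^c$.*

**Proof.** We may assume that $\varepsilon$ is small. Fix a uniform $\tau<r_1/2$ with $\operatorname{vol}B(y,2\tau)\le\frac14\operatorname{vol}B(p,r_1/2)$. For $z\notin B(y,2\tau)$, let $z'$ be the point of $[z,y]$ at distance $\tau$ from $z$. Comparison of densities in polar coordinates about $y$ gives $\operatorname{vol}\{z:z'\in Z\}\le C\theta$.

Fix $\theta$ small and $\Lambda$ large. By Lemma 1, for every $\gamma<1/2$ there is $z\in B(p,r_1/2)\setminus B(y,2\tau)$ with
$$z,z'\notin Z,\qquad\int_{[z,y]\setminus B(y,\gamma)}\varrho^{-1}\le\Lambda\ln\frac1\gamma .$$
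Then
$$d(z,z')+d(z',y')-d(z,y')\le2\varepsilon. \tag{2.6}$$
Let $\xi,\xi'$ be unit speed shortest geodesics from $z'$ to $y$ and $y'$, and let $\alpha$ be the angle between them.

*Case (A).* Apply Lemma 4 with $\sigma=\varepsilon^{1/10}$, $c_0\le c_*$, a large uniform $C_2$, $\psi=\varrho\circ\xi$ and $l=d(z',y)-\gamma$.

Cut the corner at $z'$ at distance $\rho s_0$, where $\rho\le1$. By (2.4), this shortens the broken geodesic by at least $s_0(c\rho\alpha^2-C\rho^2)$. So (2.6) gives $\alpha\le C(\varepsilon/s_0)^{1/4}\le\sigma^2$.

Let $E_j$ be the distance between $(\xi,\dot\xi)$ and $(\xi',\dot\xi')$ at time $t_j$, in the rescaled chart at $\xi(t_j)$. Consecutive transition maps are bounded in $C^2$, since the Christoffel symbols are bounded. By (2.4) and Gronwall's lemma, $E_{j+1}\le C(E_j+\sigma_j)$ as long as $E_j$ is small. With $C_2\ge2C$ we get $E_j\le\sigma_j$ for all $j$. Hence $d(\xi(l),\xi'(l))\le C\sigma_m\le\gamma$, and $d(y,y')\le4\gamma$.

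*Case (B).* By Lemma 2, cutting the corner at a small distance $\rho$ gains at least $c\rho\alpha^2-C\rho^{3/2}$. Hence $\alpha\le C\varepsilon^{1/6}$. By the same lemma, for nearby points $x,x'$, the point
$$\exp_{x'}(-\exp_{x'}^{-1}x)=\exp_x(2\exp_x^{-1}x')$$
is uniformly Lipschitz in each of $x$ and $x'$.

Divide $l=d(z',y)$ into a uniform number of short equal steps. This formula gives each division point of a geodesic from the preceding two. So $d(y,\xi'(l))\le C\alpha$, while $d(\xi'(l),y')\le\varepsilon$. ∎

## 3. Wave equation: unique continuation up to the light cone

A *wave* is a finite linear combination of the functions $e^{\pm it\sqrt{\lambda_j}}\varphi_j(x)$. For a wave $u$, the function $e^{\tau\Delta}u$ is the convolution of $u$ in time with $G_\tau(t)=(4\pi\tau)^{-1/2}e^{-t^2/4\tau}$.

**Theorem 3.** *Fix $\theta,r_1>0$. There are $a,c>0$ such that the following holds for $M\in\mathbf M$, small $\sigma$ and $\gamma=\sigma^a$. Each $x\in M$ has an exceptional set $Z_x$ of volume at most $\theta$. Let $z\notin Z_x$ and $T\ge d(x,z)+8\gamma$. If $u$ is a wave with $|u|\le1$ and*
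$$|u(y,t)|\le\exp\big(-(T-|t|-d(y,z))_+^2/\sigma\big)\qquad\text{for }y\in B(z,r_1),\ t\in\mathbb R,$$
*then $|(e^{\gamma^3\Delta}u)(x,0)|\le e^{-c/\gamma}$.*

### 3.1. A Carleman estimate

In this subsection we assume (R1) and (R2) at scale $1$. The notation $o(1)$ refers to $\sigma\to0$.

On $\Omega$ put $\kappa=|\nabla r|_g^{-2}=1+O(\sigma)$ and $L=\kappa\Delta$. Then $L$ is the weighted Laplacian of the metric $\kappa^{-1}g$ and the measure $\kappa^{-1}dV_g$. Gradients, Hessians and $L^2$ norms refer to these. We now have
$$|\nabla r|=1,\qquad\nabla^2r(\nabla r,\cdot)=0,\qquad|Lr|\le C,\qquad|\nabla^2r|\le C(1+Y).$$
Write $w_r=\partial_rw=\langle\nabla r,\nabla w\rangle$, and let $\nabla_Tw$ be the part of $\nabla w$ orthogonal to $\nabla r$.

Let $\zeta=k+i\omega$ with $k\ge0$ and $|\zeta|\le1/\sigma$. For a real weight $\Phi(r)$ write $\Phi'=\beta=k+h$, and put
$$Q=\beta^2+\omega^2,\qquad q=\beta^2-k^2+\omega^2,$$
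$$P=e^{-\Phi}(L-\kappa\zeta^2)e^\Phi,\qquad P_1=L+q,\qquad P_2=2\beta\partial_r-2ik\omega,$$
$$\|w\|_*^2=\int|h'|Q|w|^2,\qquad\mathcal N^2=\|P_1w\|^2+\|P_2w\|^2+\|w\|_*^2 .$$

**Lemma 5.** *There is a uniform $A\ge50$ such that the following holds for small $\sigma$. Let $w\in C_c^\infty(\Omega)$, and suppose that on its support*
$$\sigma^{-1/2}\le h\le\sigma^{-4},\qquad Ah/7\le|h'|\le2\sigma^{1/2}h^2,\qquad|h''|\le2h'^2/h. \tag{3.1}$$
*Then*
$$\mathcal N\le C(\|Pw\|+\|w\|_*),\qquad\|P^*w\|^2\le\tfrac{17}2\|w\|_*^2+C\|Pw\|^2. \tag{3.2}$$
*If moreover $\zeta=0$ and $h'<0$, then $\|w\|_*\le C\|Pw\|$.*

**Proof.** By (3.1),
$$\sqrt{|h'|}=o(h),\qquad|h'|+\sqrt Q=o\big(\sqrt{|h'|Q}\big). \tag{3.3}$$
The operators $P-(P_1+P_2)$ and $P^*-(P_1-P_2)$ multiply by functions of size $O(|h'|+\sqrt Q)$. Applied to $w$, they therefore have norm $o(\mathcal N)$.

Put $\mathcal L=|\nabla w|^2-q|w|^2$. Since $\langle P_1w,w\rangle$ is real, the Rellich identity for the field $\beta\nabla r$ gives
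$$-\operatorname{Re}\langle P_1w,P_2w\rangle=\int2h'\big(|w_r|^2+\beta^2|w|^2\big)+2\beta\,\nabla^2r(\nabla_Tw,\nabla_T\bar w)-(h'+\beta Lr)\mathcal L .$$
We estimate its terms using
$$w_r=\frac{ik\omega}\beta w+\frac{P_2w}{2\beta}. \tag{3.4}$$

For a real function $\psi(r)$ we have $\int\psi\mathcal L=-\operatorname{Re}\int(\psi P_1w+\psi'w_r)\bar w$. Both $\psi=h'$ and $\psi=\beta$ satisfy $|\psi'|\le2h'^2/h$. Hence (3.3) and (3.4) show that $\int h'\mathcal L$ and $\int\beta\mathcal L$ are $o(\mathcal N^2)$.

Next write $\mathcal L=|\nabla_Tw|^2+\mathcal L_0$. Since
$$0\le q-k^2\omega^2/\beta^2=(\beta^2-k^2)Q/\beta^2\le2hQ/\beta,$$
formula (3.4) gives
$$\int\beta|\mathcal L_0|\le2\int hQ|w|^2+o(\mathcal N^2)\le\frac{14}A\|w\|_*^2+o(\mathcal N^2).$$
The same bound holds for $\int\beta|\nabla_Tw|^2=\int\beta\mathcal L-\int\beta\mathcal L_0$.

Finally, Hölder's inequality and the elliptic gradient estimate in the chart (R1) give
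$$\int\beta Y|\nabla w|^2\le C\sigma^{17}\|\nabla w\|^2_{L^{2n/(n-1)}}\le C\sigma^{17}\big(\|Lw\|+\|w\|\big)^2\le C\sigma\mathcal N^2,$$
because $q\le C\sigma^{-8}$.

For large $A$ we conclude that
$$\Big|\operatorname{Re}\langle P_1w,P_2w\rangle+2\int h'\Big(\beta^2+\frac{k^2\omega^2}{\beta^2}\Big)|w|^2\Big|\le\tfrac1{10}\|w\|_*^2+o(\mathcal N^2).$$
The bracket is at most $Q$, and equals $Q$ when $\zeta=0$. All three claims follow by expanding $\|(P_1\pm P_2)w\|^2$. ∎

**Corollary 1.** *There is $\vartheta>0$ such that the following holds for small $\sigma$. If $W$ is harmonic with $|W|\le1$ on $B(x,13)$, and $|W|\le e^{-1/(5\sigma)}$ on $B(x,3)$, then $|W|+|\nabla W|\le e^{-\vartheta/\sigma}$ on $B(x,9)$.*

**Proof.** Take $\zeta=0$, $h=e^{-Ar}/(10\sigma)$ and $w=e^{-\Phi}\chi(r)W$, where $\chi=1$ on $[2,11]$ and $\operatorname{supp}\chi\subset[1,23/2]$. The last claim of Lemma 5 gives
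$$\|W\|_{L^2(2<r<10)}\le C\big(e^{-1/(10\sigma)}+e^{\Phi(10)-\Phi(11)}\big).$$
Interior estimates finish the proof. ∎

The next lemma propagates the exact growth rate $e^{kd_x}$, which corresponds to the light cone.

**Lemma 6.** *Fix $K\ge1$, let $\sigma$ be small, and put $k_0=\sigma^{-3/4}$. Let $V(y,\zeta)$ be smooth, and holomorphic in $\zeta=k+i\omega$ for $k>1$. Suppose that*
$$|V|\le e^{Kk},\quad|(\Delta-\zeta^2)V|\le|\zeta|e^{K\sigma k^2}\ \text{ on }B(x,9),\qquad|V|\le Ke^{kd_x+K\sigma k^2}\ \text{ on }B(x,3).$$
*Then, for $k\ge k_0$,*
$$|V|\le\exp\big(Ck_0+kd_x+C\sigma k|\zeta|\big)\qquad\text{on }B(x,6).$$

**Proof.** For $|\zeta|\ge1/\sigma$ this follows from the first hypothesis. We work on the compact set $\mathcal D=\{k\ge k_0,\ |\zeta|\le1/\sigma\}$.

*Step 1: the weight.* For $r<7$ put
$$H=8K\sigma\Big(\frac7{7-r}\Big)^Ak|\zeta|,\qquad\Phi=kr+H.$$
Then $H\ge\sigma^{-1/2}$, $h=AH/(7-r)$ and $Hh'=(1+1/A)h^2$.

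Define $r_*$ by $(7/(7-r_*))^A=1/\sigma$. Let $v=\chi(r)V$, where $\chi=1$ on $[2,r_*]$, $\operatorname{supp}\chi\subset[1,(r_*+7)/2]$ and $\|\chi\|_{C^2}\le1/\sigma$. Conditions (3.1) hold on the support of $v$.

The function $F=(L-\kappa\zeta^2)v$ satisfies
$$|F|+|\partial_\zeta F|\le\sigma^{-C}e^{kr+H/2}. \tag{3.5}$$
To see this, bound $\nabla V$ by interior estimates on balls of radius $\sigma$. Use the third hypothesis where $r\le2$, and $H\ge8Kk|\zeta|$ where $r\ge r_*$. Cauchy's estimate on unit discs handles $\partial_\zeta F$.

Put $a=e^{-\Phi}v$. On $\partial\mathcal D$ we have $\|a\|\le Ce^{Kk_0}$. We shall show that $\|a\|\le\sigma^{-C}$ at any interior maximum of $\zeta\mapsto\|a\|$. The lemma then follows from interior estimates on balls of radius $\sigma$, since $H\le C\sigma k|\zeta|$ for $r\le13/2$.

*Step 2: the second derivative test.* At such a maximum put
$$b=e^{-\Phi}(\partial_\zeta v-2\Phi_\zeta v),\qquad\mathcal I=\int H|a|^2 .$$
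We have
$$\Phi_\zeta=\frac r2+\frac H2\Big(\frac1k+\frac1\zeta\Big),\qquad\Phi_{\zeta\bar\zeta}=\frac{3H}{4|\zeta|^2}.$$
Since $0\ge\partial_\zeta\partial_{\bar\zeta}\|a\|^2=\|b\|^2-2\int\Phi_{\zeta\bar\zeta}|a|^2$, we get
$$|\zeta|\,\|b\|\le\sqrt{3\mathcal I/2}. \tag{3.6}$$

*Step 3: a test function.* Let $w=\mu a$, where $\mu=H/(h\sqrt Q)$. Then $\|w\|_*^2=(1+1/A)\mathcal I$, and $|\mu^{(j)}|\le C\mu(h'/h)^j$ for $j=1,2$. In the identity
$$Pw=\mu e^{-\Phi}F+2\mu'(a_r+\beta a)+(L\mu)a,$$
the last two terms have norm $o(\mathcal N)$, by (3.3) and (3.4). Also $\mu P_2a=P_2w-2\beta(\mu'/\mu)w$. So (3.2) and (3.5) give
$$\|P^*w\|\le3\sqrt{\mathcal I}+\sigma^{-C},\qquad\|\mu P_2a\|\le C\sqrt{\mathcal I}+\sigma^{-C}. \tag{3.7}$$

*Step 4: the differentiated equation.* Differentiating the equation for $v$ in $\zeta$ gives
$$Pb=2\kappa\zeta a-4\Phi_{\zeta r}(a_r+\beta a)-2(L\Phi_\zeta)a+e^{-\Phi}(\partial_\zeta F-2\Phi_\zeta F).$$
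Here $\Phi_{\zeta r}=\frac12(\beta/k+h/\zeta)$. By (3.4) and (3.5), $Pb=Za+\mathcal E$, where
$$Z=2\zeta-2\Big(\frac\beta k+\frac h\zeta\Big)\Big(\beta+\frac{ik\omega}\beta\Big),\qquad|\mathcal E|\le\frac Ck\big(|P_2a|+(h'+\beta)|a|\big)+\sigma^{-C}.$$
A direct computation and the arithmetic–geometric mean inequality give
$$-\operatorname{Re}Z=2h\Big(1+\frac\beta k+\frac{kQ}{\beta|\zeta|^2}\Big)\ge\frac{4h\sqrt Q}{|\zeta|}.$$
Hence $|\zeta|\,|\langle Za,w\rangle|\ge4\mathcal I$.

For the error term, note that $\mu(h'+\beta)\le3$. Also $Hk^2/|\zeta|^2\ge\sigma^2k^3\ge\sigma^{-1/4}$, so $|\zeta|\,\|a\|/k=o(\sqrt{\mathcal I})$. By (3.7),
$$|\zeta|\,|\langle\mathcal E,w\rangle|\le o(\mathcal I)+\sigma^{-C}\sqrt{\mathcal I}.$$
Since $\langle Pb,w\rangle=\langle b,P^*w\rangle$, estimates (3.6) and (3.7) yield
$$4\mathcal I\le\big(3\sqrt{3/2}+o(1)\big)\mathcal I+\sigma^{-C}\sqrt{\mathcal I}.$$
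As $3\sqrt{3/2}<4$, we obtain $\|a\|^2\le\mathcal I\le\sigma^{-C}$. ∎

### 3.2. Doubling the radius

Write $[\rho]=\min(\rho_+,1)$. In the next lemma, $\sigma$ is multiplied only by a constant.

**Lemma 7.** *There are uniform $T_0,C_1\ge1$ such that the following holds for small $\sigma$. Let $x$ be $\sigma$-regular at scale $1$, let $T\ge T_0$, and put $\rho=T-|t|-d_x$. If $u$ is a wave with $|u|\le1$, and $|u|\le e^{-[\rho]^2/\sigma}$ on $B(x,3)\times\mathbb R$, then for some $\tau\le C_1\sigma$*
$$|e^{\tau\Delta}u|\le\exp\big(-[\rho-C_1\sigma^{1/8}]^2/(C_1\sigma)\big)\qquad\text{on }B(x,6)\times\mathbb R.$$

**Proof.** Let $u_1=G_{T_1^2\sigma}*u$ and $T_0=T_1+4$, with $T_1$ to be chosen. For $|t|\le T-T_0$, the function $(y,t')\mapsto u_1(y,t+it')$ is harmonic on $M\times\mathbb R$. For $|t'|\le13$ it is bounded by $\Theta=e^{43/(T_1^2\sigma)}$. If also $y\in B(x,3)$, it is bounded by $\Theta(e^{-1/\sigma}+e^{-1/(4\sigma)})$.

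Apply Corollary 1 on the product, and take $T_1^2=86/\vartheta$. This gives
$$|u_1|+|\partial_tu_1|\le e^{-\vartheta/(2\sigma)}\qquad\text{on }B(x,9),\ |t|\le T-T_0. \tag{3.8}$$
Splitting the convolution at distance $[\rho]/2$ also gives $|u_1|\le2e^{-[\rho]^2/(C\sigma)}$ on $B(x,3)\times\mathbb R$.

Define
$$V=\int_{T-T_0}^\infty e^{\zeta(T-t)}u_1\,dt,\qquad\text{so that}\qquad(\Delta-\zeta^2)V=-e^{\zeta T_0}(\partial_tu_1+\zeta u_1)\big|_{t=T-T_0}.$$
On the range of integration $[\rho]\ge\rho_+/T_0$, and $T_0k-\vartheta/(2\sigma)\le C\sigma k^2$. Hence the hypotheses of Lemma 6 hold with a uniform $K$. Let $C_3$ be the constant in its conclusion, and put $\tau'=2C_3\sigma$.

Laplace inversion on the line $\operatorname{Re}\zeta=k\ge k_0$ gives, on $B(x,6)$,
$$\big|G_{\tau'}*(1_{t>T-T_0}u_1)\big|=\frac1{2\pi}\Big|\int e^{-\zeta(T-t)+\tau'\zeta^2}V\,d\omega\Big|\le C\sigma^{-1/2}e^{C_3k_0-k\rho+3C_3\sigma k^2}.$$
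If $\rho\ge C_1\sigma^{1/8}$ with $C_1$ large, take $k=[\rho]/(6C_3\sigma)$. The right side is then at most $e^{-[\rho]^2/(24C_3\sigma)}$.

The part $t<-(T-T_0)$ of $u_1$ is treated by time reversal, and the middle part by (3.8). This proves the claim with $\tau=T_1^2\sigma+\tau'$. For $\rho<C_1\sigma^{1/8}$ it only asserts $|e^{\tau\Delta}u|\le1$. ∎

### 3.3. Proof of Theorem 3

Let $\mathcal G=\{\varrho\ge\gamma^{3n}\}$. By (2.3), $\operatorname{vol}(M\setminus\mathcal G)\le C\gamma^{3n}$, so we can fix $x''\in\mathcal G\cap B(x,\gamma)$. On $B(x'',\gamma^{3n}/4)$ we have $\varrho\ge\gamma^{3n}/2$. By Lemma 1,
$$\int_{[z,x'']}\varrho^{-1}\le C\ln\frac1\gamma$$
for all $z$ outside a set $Z_x$ of volume at most $\theta$.

*Points of $\mathcal G$.* Let $x'\in\mathcal G\cap B(x,\gamma)$. Lemma 1 with $\rho=2\gamma$ gives $y\in B(x,\gamma)$ such that $[x'',y]$ and $[y,x']$ obey the same bound. Let $\xi:[0,l]\to M$ be the broken geodesic $z\to x''\to y\to x'$. Then $l\le T-3\gamma$.

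Apply Lemma 4 with
$$\psi(t)=\min\big(\varrho(\xi(t)),\,l+\gamma-t\big),\qquad c_0=\min(c_*,1/T_0,1/4),\qquad C_2=4C_1.$$
Its hypotheses hold with a uniform $\Lambda\ge3n$, and it determines $a$. Put $x_j=\xi(t_j)$ and
$$T^{(j)}=T-t_j-C_1\sum_{i<j}\sigma_i^{1/8}\ \ge\ l-t_j+2\gamma\ \ge\ T_0s_j .$$
We claim that there are $\tau_j\le\sigma_j$ with
$$|e^{\tau_j\Delta}u|\le\exp\Big(-\min\big(s_j,(T^{(j)}-|t|-d_{x_j})_+\big)^2/\sigma_j\Big)\qquad\text{on }B(x_j,3s_j)\times\mathbb R.$$
For $j=0$ this follows from the hypothesis, with $\tau_0=0$.

For the inductive step, rescale space and time by $s_j$. Apply Lemma 7 with parameter $\sigma_j/s_j^2\in[\sigma_j,\gamma]$; Lemma 3 provides the regularity. The claim for $j+1$ follows, since $d(x_j,x_{j+1})\le s_j$ and $s_{j+1}\le\frac32s_j$.

At $j=m$ we have $s_m\le\gamma$, and we obtain $|e^{\tau_m\Delta}u(x',t)|\le e^{-s_m^2/\sigma_m}\le e^{-1/\gamma}$ for $|t|\le\gamma$. One more Gaussian convolution gives
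$$|e^{\tau\Delta}u(x',0)|\le2e^{-1/(4\gamma)}\qquad\text{for }x'\in\mathcal G\cap B(x,\gamma),\quad\gamma^3/2\le\tau\le\gamma^3. \tag{3.9}$$

*The point $x$.* Let $S_j$ be the maximum of $|e^{(\gamma^3-j\gamma^5)\Delta}u(\cdot,0)|$ on the closed ball $\overline B(x,j\gamma^2)$. By (2.1), the probability density $p_{\gamma^5}(y,\cdot)$ gives mass at most $1/2$ to $M\setminus\mathcal G$. It gives mass at most $Ce^{-c/\gamma}$ to the complement of $B(y,\gamma^2)$. With (3.9), this yields
$$S_j\le\tfrac12S_{j+1}+Ce^{-c/\gamma}\qquad\text{for }j+1<1/\gamma.$$
Since $S_j\le1$, iteration gives $S_0\le e^{-c/\gamma}$. ∎

## 4. Proof of Theorem 1

Since $d_{GH}\le D$, we may assume that $\delta$ is small. Put $\varsigma=1/\ln\frac1\delta$. Define $U:L^2(M_2)\to L^2(M_1)$ by $U\varphi^2_j=\psi_j$ for the indices in Definition 2, and $U\varphi_j^2=0$ otherwise. The roles of $M_1$ and $M_2$ can be exchanged, with $U^*$ in place of $U$, at the cost of doubling $\delta$ in condition 3.

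### 4.1. Transplanted waves

For $y\in M_2$ consider the wave
$$u_y(\cdot,t)=\sum_j\varphi_j^2(y)\,e^{\varsigma\Delta_1}\cos\big(t\sqrt{-\Delta_1}\big)\psi_j$$
on $M_1$. By (2.2), $|u_y|\le\varsigma^{-C}$.

Interpolating between the $L^2$ bound of Definition 2 and (2.2) gives
$$|\psi_j-\varphi^2_j\circ\Psi|\le C(1+\lambda_j^2)^C\delta^{2/(n+2)}\qquad\text{on }B(p_1,3r_0/4).$$
Eigenvalues in one interval differ by less than $\delta$, and those beyond $1/\delta$ are damped by $e^{-\varsigma\lambda}$. Hence, for $x'\in B(p_1,3r_0/4)$ and $|t|\le D$,
$$u_y(x',t)=\big\langle\cos\big(t\sqrt{-\Delta_2}\big)p_{\varsigma/2}(\Psi x',\cdot),\,p_{\varsigma/2}(y,\cdot)\big\rangle+O(\varsigma^{-C}\delta^c).$$
Let $\rho=(d_2(\Psi x',y)-|t|)_+$, and cut both heat kernels at distance $\rho/2$ from their centres. Finite propagation speed and (2.1) bound the inner product by $\varsigma^{-C}e^{-\rho^2/(C\varsigma)}$. The error obeys the same bound, because $\delta=e^{-1/\varsigma}$ and $\rho\le D$.

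Thus, for each $z\in B(p_1,r_0/2)$, the wave $\varsigma^Cu_y$ satisfies the bounds in Theorem 3 with
$$r_1=r_0/8,\qquad\sigma=C\varsigma,\qquad T=d_2(\Psi z,y)-\delta .$$
Let $\theta$ be given by Proposition 1 for the radius $r_0/5$, and use Theorem 3 with $\theta/10$. Put $\gamma=\sigma^a$ and $\tau=\varsigma+\gamma^3$. The kernel $K(x,y)$ of $K=e^{\tau\Delta_1}U$ then satisfies, for a uniform $c_1>0$,
$$|K(x,y)|\le e^{-c_1/\gamma}\quad\text{if }d_2(\Psi z,y)\ge d_1(z,x)+9\gamma\text{ for some }z\in B(p_1,r_0/2)\setminus Z_x. \tag{4.1}$$
The symmetric statement holds for $e^{\tau\Delta_2}U^*$, whose kernel differs from that of $K^*$ by $O(\varsigma^{-C}\delta)$.

### 4.2. The correspondence

Let $\mathcal R=\{(x,y):|K(x,y)|>2e^{-c_1/\gamma}\}$. For $(x,y)\in\mathcal R$, (4.1) and its counterpart give
$$|d_1(z,x)-d_2(\Psi z,y)|\le9\gamma\qquad\text{for }z\in B(p_1,r_0/4)\setminus(Z_x\cup\Psi^{-1}Z_y).$$
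By Proposition 1, the set of points related to any given point has diameter at most $\eta=C\gamma^c$. Likewise $(p_1,y)\in\mathcal R$ implies $d_2(y,p_2)\le\eta$, because $|d_1(z,p_1)-d_2(\Psi z,p_2)|\le\delta$.

For $0\le s\le1/2$, Definition 2 and (2.2) give
$$(Ke^{s\Delta_2}K^*)(x,x')=p_{s+2\tau}(x,x')+O(\varsigma^{-C}\delta). \tag{4.2}$$
Taking $s=0$ and $x=x'$ shows that $\int|K(x,y)|^2dy\ge c$. So every $x$ is related to some $y$. By symmetry, every $y$ is related to some $x$.

Let $(x,y),(x',y')\in\mathcal R$. Outside $\overline B(y,\eta)$ we have $|K(x,\cdot)|\le2e^{-c_1/\gamma}$, and similarly for $x'$. Recall the Davies–Gaffney inequality: $|\langle e^{s\Delta}f,f'\rangle|\le e^{-d^2/4s}\|f\|\|f'\|$ when the supports are at distance $d$. With (2.1) and (4.2) it gives
$$c\,e^{-d_1(x,x')^2/4s}\le\gamma^{-C}\Big(e^{-(d_2(y,y')-2\eta)_+^2/4s}+e^{-c_1/\gamma}\Big).$$
For $s=\sqrt\gamma$ the last term is absorbed by the left side. Taking logarithms,
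$$d_2(y,y')\le d_1(x,x')+2\eta+C\gamma^{1/5}.$$
The reverse inequality follows by symmetry.

So $\mathcal R$ is a correspondence with distortion at most $C\gamma^c$, and it relates $p_1$ to a point within $\eta$ of $p_2$. Hence $d_{GH}\le C\gamma^c\le C(\ln\frac1\delta)^{-ac}$. ∎

## 5. Proof of Theorem 2

We place a fine oblique grating in a well between two necks, and then shift its phase. The grating and the walls of the well reflect rays, and the two reflections generate a group of order six. As a result, a wave that enters the well can leave only with its original angular momentum, and the shift is invisible.

In this section the constants depend only on $n$ and $m$.

### 5.1. The metrics

Let $\Sigma=(\mathbb R/10^5\mathbb Z)\times(\mathbb R/2\pi\mathbb Z)$, with coordinates $(r,\theta)$ and flat Laplacian $\Delta_0$. Put $\nu=10^{-3}$ and $b=1/\sqrt3$.

Take a smooth even function of $r$ with values in $[\nu^2,1]$, equal to $1$ for $|r|\le3$ and to $\nu^2$ for $|r|\ge4$. Near each of the points $P_\pm=(\pm10,0)$, multiply it by $\exp(2t\phi((\cdot-P_\pm)/t))$. Here $\phi$ is radial and compactly supported, and $\Delta_0\phi$ has a unique, nondegenerate maximum at $0$. Call the result $w_*$. For a small fixed $t$, the curvature of $w_*(dr^2+d\theta^2)$ attains its negative minimum exactly at $P_\pm$, and nondegenerately.

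A *Gevrey cut-off* is a real compactly supported function of Gevrey class $2$. Its Fourier transform is $O(e^{-c|s|^{1/2}})$. The same holds for its derivatives, and for their products with functions holomorphic and bounded in a fixed neighbourhood of their support.

Fix a Gevrey cut-off $\chi$ supported in $[-1,1]$ and equal to $1$ near $0$. For a large integer $N$ and $\alpha\in[0,\pi]$, put
$$\epsilon=N^{-m},\qquad y=N(\theta+br)+\alpha,\qquad w_\alpha=w_*+\epsilon\chi(r)\cos y .$$
Let $M_\alpha$ be the product of $(\Sigma,w_\alpha(dr^2+d\theta^2))$ with a flat $(n-2)$-torus of diameter at most $1$. These metrics are bounded in $C^m$. Let $B$ be a small ball centred at a point with $r=50$. We compare $M_0$ and $M_\pi$.

### 5.2. The grating exerts no torque

**Lemma 8.** *Let $\lambda\in\mathbb R$ and $k=\sqrt{\lambda_+}$. If $(\Delta_0+\lambda w_\alpha)u=0$ on $\{|r|<6\}$ and $\|u\|_{L^2(|r|<6)}\le1$, then*
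$$\Big|\lambda\int\partial_\alpha w_\alpha\,|u|^2\,dr\,d\theta\Big|\le(N+k)^Ce^{-c\sqrt N}.$$

**Proof.** Call a quantity *negligible* if it has a bound of this form. Write $u=\sum u_j(r)e^{ij\theta}$ and $J_j=\operatorname{Im}(\bar u_ju_j')$. The flux $J_j$ is constant on $(-6,-1]$ and on $[1,6)$. Let $[J_j]$ be the right value minus the left value. The equation gives
$$\sum_j[J_j]=0,\qquad\sum_jj[J_j]=\frac\lambda{4\pi}\int\partial_\theta w_\alpha|u|^2=\frac{N\lambda}{4\pi}\int\partial_\alpha w_\alpha|u|^2 .$$
For $4\le|r|<6$ we have $u_j''=(j^2-\lambda\nu^2)u_j$. Evaluating the flux at $r=\pm5$ gives
$$|[J_j]|\le Ce^{-c|j|}\qquad\text{if }|j|\ge\max(2\nu k,N/2). \tag{5.1}$$

It remains to show that $[J_{j_1}]$ is negligible for each remaining index $j_1$. Residue classes modulo $N$ decouple, so we may assume that only $j\in j_1+N\mathbb Z$ occur. Put $\kappa_j=\sqrt{k^2-j^2}$, which may be imaginary.

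*Case 1: $k\le N/(4\nu)$.* Then $|j_1|<N/2$, and (5.1) applies to all other $j$ in the class. The claim follows from $\sum[J_j]=0$.

*Case 2: $N/(4\nu)<k\le N^3$ and $|j_1|<2\nu k$.* Let $(s,j)$ be the Fourier variables on $\mathbb R\times S^1$, and put $\mathsf p(s,j)=s-bj$. Multiplication by $e^{\pm iy}$ preserves $\mathsf p$.

On the circle $s^2+j^2=k^2$, with polar angle $\varphi$, the reflection $\varphi\mapsto\pi-\varphi$ preserves $j$. The reflection $\varphi\mapsto-\pi/3-\varphi$ preserves $\mathsf p=\frac{2k}{\sqrt3}\cos(\varphi+\frac\pi6)$. They generate a group of order six. The orbit $O$ of $(\kappa_{j_1},j_1)$ has one point within angle $0.003$ of each multiple of $\pi/3$. The set $\mathsf p(O)$ lies within $k/100$ of $\{0,\pm k\}$.

Let $\Gamma$ be the set of points of the circle with $j\in j_1+N\mathbb Z$. At most six of them lie within arc distance $N/10$ of $O$. So for some $\tau=10^{-2i}N$ with $1\le i\le7$, no point of $\Gamma$ has its arc distance to $O$ in $(\tau/10,10\tau)$.

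The points of $\Gamma$ within $\tau/10$ of $O$ form a set $\Gamma_0=\{(\pm\kappa_j,j):j\in\mathcal J\}$. Here $j_1\in\mathcal J$, and every other $j\in\mathcal J$ has $|j|\ge k/2$.

Let $I\subset\mathbb R$ be the $\tau$-neighbourhood of $\mathsf p(O)$. Near $O$, the derivative of $\mathsf p$ in arc length has modulus between $1/2$ and $6/5$. Moreover $\mathsf p$ is monotone on two half circles, which the second reflection interchanges. Therefore
$$\Gamma\cap\mathsf p^{-1}(I)=\Gamma_0,\qquad\operatorname{dist}(\mathsf p(\Gamma),\partial I)\ge\tau/2. \tag{5.2}$$
For the modes with $|j|>k$ we have
$$|s\mp\kappa_j|\ge\tau/4\qquad\text{whenever }\operatorname{dist}(\mathsf p(s,j),I)\le\tau, \tag{5.3}$$
since otherwise $|\mathsf p|$ would be within $\tau$ of $k/\sqrt3$.

Let $\beta(r)$ be a Gevrey cut-off equal to $1$ for $|r|\le3/2$ and supported in $|r|\le5/2$. Put $v=\beta u$ and $W=\epsilon k^2\chi\cos y$. Then
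$$(\Delta_0+k^2+W)v=F,\qquad F_j=2\beta'u_j'+\beta''u_j,$$
and
$$|\hat F_j(s)|\le Ck\|u_j\|\max_\pm e^{-c|s\mp\kappa_j|^{1/2}}. \tag{5.4}$$
To prove (5.4), use $u_j''=-\kappa_j^2u_j$ on the two intervals $1\le|r|\le3$. If $\kappa_j^2\ge1$, then $u_j$ is there a combination of $e^{\pm i\kappa_jr}$ with coefficients $O(\|u_j\|)$. If $\kappa_j^2<1$, it extends holomorphically to a fixed neighbourhood of $\operatorname{supp}\beta'$, with bound $Ce^{-c|\kappa_j|}\|u_j\|$.

We now use a Combes–Thomas argument. Let $\mathsf d=(\tau/4-\operatorname{dist}(\mathsf p,\partial I))_+$ and $\mathsf w=e^{c'\sqrt{\mathsf d}}$, with $c'$ small. By (5.2)–(5.4), on $\{\mathsf d>0\}$ we have $|k^2-s^2-j^2|\ge1$ and $\|\mathsf w\hat F\|_{L^2(\mathsf d>0)}\le Ck$. Multiplication by $W$ has norm at most $C\epsilon k^2\le1/2$ for the norm $\|\mathsf w\hat v\|$. Hence
$$\|\mathsf w\hat v\|\le C+Ck+\tfrac12\|\mathsf w\hat v\|.$$
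So $\hat v$ is negligible in $L^2$ where $\operatorname{dist}(\mathsf p,\partial I)\le\tau/8$.

Let $\Pi$ be the Fourier multiplier $1_I(\mathsf p)$. Then
$$\operatorname{Im}\langle F,\Pi v\rangle=\operatorname{Im}\langle W(1-\Pi)v,\Pi v\rangle.$$
This is negligible, since up to negligible errors the spectra of $\Pi v$ and $(1-\Pi)v$ are $\tau/4$ apart in $\mathsf p$.

By (5.2)–(5.4), $\Pi F$ differs negligibly from $\sum_{j\in\mathcal J}F_je^{ij\theta}$. Also $\operatorname{Im}\int F_j\bar v_j=\int(\beta^2)'J_j=-[J_j]$. So $\sum_{j\in\mathcal J}[J_j]$ is negligible, and (5.1) leaves only $[J_{j_1}]$.

*Case 3: $k>N^3$ and $|j_1|<2\nu k$.* For each unit vector $\mathsf e=(\pm\kappa_{j_1},j_1)/k$ we construct a WKB solution that crosses the grating undeflected.

For small $c'$, the functions $f=\sum_lf_l(r)e^{ily}$ form a Banach algebra under a multiple of the norm
$$\sum_le^{|l|}\Big(\int e^{c'|s|^{1/2}}|\hat f_l(s)|\,ds+\sup_re^{c'(N(|r|-1)_+)^{1/2}}|f_l(r)|\Big).$$
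Let $\chi_1$ be an even Gevrey cut-off, supported in $|s|\le1/10$ and equal to $1$ near $0$. Define $\mathcal T$ on the $l$-th coefficient by the vector multiplier
$$1_{|l|\le N}\,\chi_1(s/N)\,\frac{\eta}{2\mathsf e\cdot\eta+|\eta|^2/k},\qquad\eta=(s+lbN,\,lN).$$
For $l=0$ the factor $s$ cancels. For $0<|l|\le N$ we have $|2\mathsf e\cdot\eta|\ge0.9|l|N$ and $|\eta|^2/k\le2|l|$ on the support. So the multipliers are uniformly Gevrey functions of $s/N$, and $\mathcal T$ is uniformly bounded.

The contraction principle solves $f=\epsilon\chi\cos y-\mathcal Tf\cdot\mathcal Tf$ with $\|f\|\le C\epsilon$. We have $\mathcal Tf=\nabla S$ for a function $S$ on the cylinder with $S(0,0)=0$.

Deleting $|\eta|^2/k$ from the multiplier changes $\mathcal T$ by $O(N^2/k)$ and makes the solution real. Hence $k|\operatorname{Im}S|\le C$ for $|r|\le3$. There the function $\psi=e^{ik(\mathsf e\cdot(r,\theta)+S)}$ has modulus comparable to $1$, and
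$$(\Delta_0+k^2w_\alpha)\psi=k^2\psi\,\big(1-1_{|l|\le N}\chi_1(s/N)\big)f .$$
The right side is negligible, by the choice of norm. So is $\nabla S$ at $r=\pm2$. On these circles $\psi$ therefore has the Cauchy data of $a_\pm e^{ik\mathsf e\cdot(r,\theta)}$, for constants $a_\pm$, up to negligible errors.

Green's formula for $(\psi,\psi)$ shows that $|a_+|-|a_-|$ is negligible. Green's formula for $(u,\psi)$ then shows that the coefficient of $e^{ik\mathsf e\cdot(r,\theta)}$ in $u$ has the same modulus on both sides, up to a negligible error. If $u_{j_1}=c_+e^{i\kappa_{j_1}r}+c_-e^{-i\kappa_{j_1}r}$, then $J_{j_1}=\kappa_{j_1}(|c_+|^2-|c_-|^2)$. So $[J_{j_1}]$ is negligible. ∎

### 5.3. The spectral data are close

Take $N=\lceil(C_4\ln\frac1\delta)^2\rceil$. For large $C_4$, the factor $\mathsf r=e^{-c\sqrt N}$ of Lemma 8 is smaller than any prescribed power of $\delta$. The constants below do not depend on $C_4$.

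Let $\mathcal S$ be the spectrum of $M_0$ in $[0,4/\delta]$. It has $J\le C\delta^{-n/2}$ elements, counted with multiplicity. Put $t=\delta/(10J)$.

*Eigenvalues.* Along an analytic eigenvalue branch on $\Sigma$ we have $\dot\lambda=-\lambda\int\partial_\alpha w_\alpha|u|^2$, with $u$ normalized. By Lemma 8, the eigenvalues of $M_\alpha$ below $4/\delta$ move by at most $\delta^{-C}\mathsf r\le t^3/2$ as $\alpha$ varies.

As intervals, take the components of the $t$-neighbourhood of $\mathcal S$ that contain an eigenvalue below $1/\delta$ of $M_0$ or $M_\pi$. They satisfy condition 2 of Definition 2.

*Eigenfunctions.* For a unit vector $f\in L^2(B)$ put $F_\alpha(z)=\langle(-\Delta_\alpha-z)^{-1}f,f\rangle$. Let $z$ be real, with $|z|\le3/\delta$ and $\operatorname{dist}(z,\mathcal S)\ge t^3$. Expand $u=(-\Delta_\alpha-z)^{-1}f$ in Fourier modes $u_\xi$ on the flat torus. Then
$$\partial_\alpha F_\alpha=\sum_\xi(z-|\xi|^2)\int\partial_\alpha w_\alpha|u_\xi|^2 .$$
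By Lemma 8, the function $E=F_\pi-F_0$ satisfies $|E(z)|\le\delta^{-C}\mathsf r$.

Remove from the upper half disc of radius $3/\delta$ the discs of radius $t^3$ about $\mathcal S$. On the remaining domain, $E$ is holomorphic and $|E|\le4t^{-3}$. Consider a point $z$ with $|z|\le2/\delta$ and $\operatorname{dist}(z,\mathcal S)\ge t$. Seen from $z$, the part of the boundary on the real axis has harmonic measure at least $c-CJt^2\ge c/2$. The two-constants theorem gives $|E(z)|\le\delta^{-C}\mathsf r^{c/2}$. The same holds at $\bar z$.

Integrate $E$ over the circle that has one of our intervals as a diameter. This shows that the two spectral projections, compressed to $L^2(B)$, differ by at most $\delta^2/(2J)$ in norm.

These compressions are $\Pi_0=X_0X_0^*$ and $\Pi_\pi=X_\pi X_\pi^*$, where the columns of $X_\alpha$ are the restricted eigenfunctions. The polar decomposition and the Powers–Størmer inequality [PS] give
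$$\min_{O\text{ unitary}}\|X_0O-X_\pi\|_{HS}^2\le\|\Pi_0^{1/2}-\Pi_\pi^{1/2}\|_{HS}^2\le\|\Pi_0-\Pi_\pi\|_{\rm tr}\le\delta^2 .$$
This is condition 3. So the ISD are $\delta$-close.

### 5.4. The manifolds are far apart

Suppose that there is a correspondence between $M_\pi$ and $M_0$ with distortion at most $\rho^4$, where $\rho=N^{-m}$. Let $\mathsf k(x)$ be the least sectional curvature at $x$. We first show that related points satisfy
$$|\mathsf k(x)-\mathsf k(x')|\le C\rho. \tag{5.5}$$
Consider a hinge with sides $\rho+O(\rho^4)$ and angle $\vartheta=2\pi/3+O(\rho)$, spanning a plane of curvature $K$. Its Euclidean comparison angle is $\vartheta-\frac{\sqrt3}{12}K\rho^2+O(\rho^3)$.

Choose three points at distance $\rho$ from $x$, at mutual angles $2\pi/3$, in a plane of curvature $\mathsf k(x)$. Their comparison angles add up to $2\pi-\frac{\sqrt3}4\mathsf k(x)\rho^2+O(\rho^3)$. Passing to related points changes each comparison angle by $O(\rho^3)$. The three true angles at $x'$ add up to at most $2\pi$. Hence $\mathsf k(x')\le\mathsf k(x)+C\rho$, and (5.5) follows by symmetry.

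By (5.5), the partners of $(P_\pm,0)$ project to within $C\sqrt\rho$ of $\{P_+,P_-\}$. They project near different points, since the flat torus has diameter at most $1$.

Let $o=(0,0)\in\Sigma$, and let $x\in\Sigma$ be the projection of a partner of $(o,0)\in M_\pi$. In the metric defined by $w_*$ we then have
$$d(x,P_\pm)\le d(o,P_\pm)+C\sqrt\rho\qquad\text{for both signs}.$$
This metric is radial in the coordinate discs of radius $2$ about $P_\pm$, and independent of $\theta$ for $|r|\le9$. So the segment $\theta=0$ through $o$ is the shortest path from $P_-$ to $P_+$. A path that is longer by at most a small $\eta$ has $|\theta|\le C\sqrt\eta$ while it crosses $|r|\le9$.

Hence $|x|\le C\rho^{1/4}=o(1/N)$. At such points $\mathsf k\ge0$ in $M_0$. In $M_\pi$, however, $\mathsf k(o,0)\le-c\epsilon N^2=-cN^2\rho$. This contradicts (5.5) for large $N$.

Therefore $d_{GH}(M_0,M_\pi)\ge\frac12N^{-4m}\ge c(\ln\frac1\delta)^{-8m}$. ∎

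## References

- [AC] M. Anderson, J. Cheeger, $C^\alpha$-compactness for manifolds with Ricci curvature and injectivity radius bounded below, *J. Differential Geom.* 35 (1992).
- [AKKLT] M. Anderson, A. Katsuda, Y. Kurylev, M. Lassas, M. Taylor, Boundary regularity for the Ricci equation, geometric convergence, and Gel'fand's inverse boundary problem, *Invent. Math.* 158 (2004).
- [Be] P. Bérard, Transplantation et isospectralité I, *Math. Ann.* 292 (1992).
- [BILL] D. Burago, S. Ivanov, M. Lassas, J. Lu, Quantitative stability of Gel'fand's inverse boundary problem, arXiv:2012.04435.
- [BK] M. Belishev, Y. Kurylev, To the reconstruction of a Riemannian manifold via its spectral data (BC-method), *Comm. PDE* 17 (1992).
- [BKL] R. Bosi, Y. Kurylev, M. Lassas, Reconstruction and stability in Gel'fand's inverse interior spectral problem, arXiv:1702.07937.
- [BKL2] R. Bosi, Y. Kurylev, M. Lassas, Stability of the unique continuation for the wave operator via Tataru inequality and applications, arXiv:1506.04318.
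- [BLOS] L. Busch, M. Lassas, L. Oksanen, M. Salo, On exponential instability of an inverse problem for the wave equation, arXiv:2506.23559.
- [CC] J. Cheeger, T. Colding, Lower bounds on Ricci curvature and the almost rigidity of warped products, *Ann. of Math.* 144 (1996).
- [CFL] F. Chiarenza, M. Frasca, P. Longo, Interior $W^{2,p}$ estimates for nondivergence elliptic equations with discontinuous coefficients, *Ricerche Mat.* 40 (1991).
- [CN] J. Cheeger, A. Naber, Regularity of Einstein manifolds and the codimension 4 conjecture, arXiv:1406.6534.
- [CY] J. Cheeger, S.-T. Yau, A lower bound for the heat kernel, *Comm. Pure Appl. Math.* 34 (1981).
- [DW] X. Dai, G. Wei, A comparison-estimate of Toponogov type for Ricci curvature, *Math. Ann.* 303 (1995).
- [FILLN] C. Fefferman, S. Ivanov, M. Lassas, J. Lu, H. Narayanan, Reconstruction and interpolation of manifolds II, arXiv:2111.14528.
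- [FO] S. Filippas, L. Oksanen, On the blowup of quantitative unique continuation estimates for waves and applications to stability estimates, arXiv:2502.13040.
- [HL] S. Honda, J. Lu, Gel'fand's inverse problem under Ricci curvature bounds, arXiv:2602.14527.
- [KRS] H. Koch, A. Rüland, M. Salo, On instability mechanisms for inverse problems, arXiv:2012.01855.
- [LL] C. Laurent, M. Léautaud, Quantitative unique continuation for operators with partially analytic coefficients, *J. Eur. Math. Soc.* 21 (2019).
- [Lu] J. Lu, Stability of Gel'fand's inverse interior spectral problem for Schrödinger operators, arXiv:2507.15560.
- [LY] P. Li, S.-T. Yau, On the parabolic kernel of the Schrödinger operator, *Acta Math.* 156 (1986).
- [Ma] N. Mandache, Exponential instability in an inverse problem for the Schrödinger equation, *Inverse Problems* 17 (2001).
- [PS] R. Powers, E. Størmer, Free states of the canonical anticommutation relations, *Comm. Math. Phys.* 16 (1970).
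- [Ro] L. Robbiano, Théorème d'unicité adapté au contrôle des solutions des problèmes hyperboliques, *Comm. PDE* 16 (1991).
- [Ta] D. Tataru, Unique continuation for solutions to PDE's; between Hörmander's theorem and Holmgren's theorem, *Comm. PDE* 20 (1995).
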